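\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
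\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title{On prime values of binary cubic forms in narrow sectors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11N32 primary, 11N36 secondary}

\begin{abstract}
We prove that there are infinitely many primes $x^3+2y^3$ with $0<y\le x^{7/10+\eps}$. This sequence has about $N^{17/30}$ elements up to $N$. The previous exponents, due to Li, were $62/67$ and $43/67$. More generally, we give a lower bound of the correct order for the prime values of any irreducible binary cubic form without a fixed prime divisor in sectors of this width. The main ingredient is a Type II estimate which covers the whole range allowed by the size of the sequence, except for its midpoint. It is still non-trivial for $y\le x^{1/2+\eps}$, where the sequence is almost as sparse as $n^2+1$. There we show that the form is infinitely often a product of exactly $k$ primes, for each $k\ge3$.
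\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Say that a sequence has size $N^{\lambda}$ if it has about $N^\lambda$ elements up to $N$. Landau's problem on primes $n^2+1$ concerns a sequence of size $N^{1/2}$, and progress towards it may be measured by the size of the polynomial sequences in which primes can be found. Friedlander and Iwaniec \cite{FI} reached $N^{3/4}$ with $a^2+b^4$, and Heath-Brown \cite{hb} reached $N^{2/3}$ with $x^3+2y^3$. The latter result was extended to general binary cubic forms by Heath-Brown and Moroz \cite{hbm}, and Maynard \cite{maynard} treated incomplete norm forms of higher degree. Recently Grimmelt, Merikoski, Pandey and Pascadi \cite{gmpp} handled $n^2+h\le N$ for almost all $h\le N^{2/5}$.

Another way to make a sequence sparse is to restrict one variable of a form. For $a^2+b^2$ a great deal is known. Building on work of Fouvry and Iwaniec \cite{fouvryi}, Merikoski \cite{merikoski} allowed $b$ to lie in an arbitrary set that is sparse by a small power. Harman and Lewis \cite{hl} allowed $b\le N^{0.119}$, which gives size $N^{0.619}$. For cubic forms there is much less room, since $N^{2/3}$ is already at the limit of the usual sieve identities. Li \cite{li} crossed this limit by finding primes $x^3+2y^3$ with $y\le x^{62/67+\eps}$. His sequence has size $N^{43/67+\eps}$, where $43/67=0.641\ldots$, and it is the record quoted in \cite{merikoski}. We go down to $N^{17/30+\eps}$, where $17/30=0.566\ldots$.

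\begin{theorem}\label{qualthm}
For every $\eps>0$ there are infinitely many primes of the form $x^3+2y^3$ with $0<y\le x^{7/10+\eps}$.
\end{theorem}

Neither the form nor the direction $y=0$ is special. Let $F\in\ZZ[x,y]$ be an irreducible cubic form, and let $\nu(d)$ be the number of pairs $(x,y)$ modulo $d$ with $d\mid F(x,y)$. We assume throughout that $\nu(p)<p^2$ for all primes $p$, so that by the prime ideal theorem
\[
\fS:=\prod_p\Big(1-\frac{\nu(p)}{p^2}\Big)\Big(1-\frac1p\Big)^{-1}
\]
converges to a positive number. Fix a compact interval $J$ on which $F(1,s)\neq0$. For $s\in J$ and $Y=X^{1-\kappa}$ put
\[
\mathcal R:=\{(x,y)\in\ZZ^2:\ X\le x\le 2X,\ \ Y\le y-sx\le 2Y\}.
\]

\begin{theorem}\label{mainthm}
Let $0<\kappa<3/10$. For all sufficiently large $X$ and all $s\in J$,
\[
\#\{(x,y)\in\mathcal R:\ |F(x,y)|\text{ is prime}\}\ \ge\ \frac1{20}\cdot\frac{\fS XY}{3\log X}.
\]
\end{theorem}

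Theorem \ref{qualthm} is the case $F=x^3+2y^3$, $s=0$, $\kappa=3/10-\eps/2$. Our arithmetic information goes considerably further than this. It breaks the parity barrier for sequences of size $N^{1/2+\eps}$.

\begin{theorem}\label{kthm}
Let $0<\kappa<1/2$ and $k\ge3$. For all sufficiently large $X$ and all $s\in J$ there are $\gg XY/\log X$ pairs $(x,y)\in\mathcal R$ such that $|F(x,y)|$ is a product of exactly $k$ distinct primes. Given $\eta>0$, these primes may all be taken less than $X^\eta$ if $k$ is large in terms of $\eta$ and $\kappa$.
\end{theorem}

Both theorems rest on a Type II estimate (Proposition \ref{typeii}) in which the smaller factor may have any norm between $X^{1+\kappa+\eps}$ and $X^{3/2-\eps}$. At the lower end the other factor has norm $X^{1-\eps}Y$, which is essentially the number of terms in the sequence. For comparison, the range used in \cite{li} stops short of $X^{3(1-\kappa)/2}$, and the result there requires $\kappa<5/67$.

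\begin{remark}
We obtain asymptotic formulas for many factorization types (Proposition \ref{products}), but not for the primes themselves. We also do not obtain the cubic analogue of \cite{merikoski}, with $y$ in an arbitrary sparse set, since the shape of $\mathcal R$ is essential to the argument. The constants are ineffective because we use Siegel's theorem.
\end{remark}

\subsection{Overview of the proof}
Take $F=x^3+2y^3$, $s=0$, $\theta=2^{1/3}$, and let $\delta=Y/X$. The Type II sums are of the form
\[
\sum_{\alpha\beta=x+y\theta,\ (x,y)\in\mathcal R}a(\alpha)b(\beta),\qquad |\beta|\asymp R,\quad|\alpha|\asymp X/R.
\]
The number $(x+y\theta)/X$ lies in the box
\[
\{u_0+u_1\delta\theta+u_2\delta^2\theta^2:\ u_j\ll1\},
\]
and our starting point is that this box is closed under multiplication, up to constants. Thus if $\beta_1$ and $\beta_2$ occur with the same $\alpha$, then $\beta_2/\beta_1$ lies in the box. The sum therefore falls apart into about $\delta^{-3}$ blocks, which are multiplicative translates of the box.

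If a block is rescaled to a cube, then $\beta$ runs over the vectors of length $\ll B=\delta R$ in a lattice of determinant $\asymp1$. This lattice can be very skew, but we show that its distortion has a third moment bounded by a power of $\log X$ (Lemma \ref{blocks}). In a typical block the narrowness of the sector has disappeared, and we can use the method of Heath-Brown \cite{hb}. After Cauchy--Schwarz, $\alpha$ is the cross product $\beta_1\times\beta_2$ divided by an integer $D\asymp\delta R^3/X$, and the divisibility by $D$ is handled by a three-dimensional large sieve. This works when $1<D<B$. The parameter $\delta$ cancels from the second inequality, which becomes $R^3<X^{3/2}$.

As in \cite{li}, the small moduli lead to Hecke characters and to large value estimates. Here we gain in two ways. First, we only need equidistribution in almost all blocks, which involves $\delta^{-3}$ characters. Secondly, a duality argument lets us impose this condition on whichever of $a$ and $b$ we prefer. We verify it for products of primes of norm greater than $\delta^{-5}$, and the larger factor has norm at least $X^{3/2}$. This is the source of the exponent $3/10$.

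Section \ref{lemmasec} collects standard tools, and Section \ref{setupsec} introduces the blocks. Type I sums are treated in Section \ref{typeisec} and Type II sums in Sections \ref{prelimsec}--\ref{coeffsec}. The theorems are proved in Sections \ref{productsec} and \ref{sievesec}.

\subsection{Notations and conventions}
\begin{itemize}
\item We fix $\kappa\in(0,1/2)$ and put $\delta=X^{-\kappa}$, $T=\delta^{-3}$, $\LL=\log X$ and $W=X^{1/(\log\LL)^2}$.
\item $K$ is the cubic field of $F$, $\OO$ is its ring of integers, and $K_\RR=K\otimes\RR$. On $K_\RR$ we have a fixed Euclidean norm $|u|$, the absolute value $\N u$ of the algebraic norm, and the measure $d^\times u=du/\N u$.
\item $\Omega$ denotes a fixed compact subset of $K_\RR^\times$, not always the same one.
\item The \emph{content} of an integral ideal, or of a non-zero vector in a lattice, is the largest positive integer dividing it. \emph{Primitive} means of content $1$.
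\item An ideal is \emph{$z$-rough} if it is coprime to $P(z)=\prod_{p<z}p$. The functions $\Lambda,\mu,\tau$ and the convolution $*$ are those on ideals. \emph{Divisor-bounded} means $\ll(\tau\LL)^{O(1)}$.
\item $A$ is an arbitrarily large constant and $\eps$ is a small one. We write $m\sim M$ for $M<m\le2M$. Implied constants may depend on $F,J,\kappa,A,\eps$ and other fixed data, but not on $s$.
\end{itemize}

\section{Lemmas}\label{lemmasec}

\subsection{Lattice points}
We use the following standard facts (see \cite{cassels}). Let $\Gamma\subset\RR^n$ be a lattice with successive minima $\lambda_1\le\dots\le\lambda_n$. Then $\prod\lambda_j\asymp\det\Gamma$, and $\lambda_n$ is comparable to the reciprocal of the first minimum of the dual lattice. There is a basis $v_j$ with $|\sum n_jv_j|\asymp\sum|n_j|\lambda_j$, so that the ball of radius $r$ about $0$ contains $\asymp\prod(1+r/\lambda_j)$ lattice points. The last statement holds for any norm, with constants depending only on $n$. For $n=2$ the Euclidean ball contains $O(1+r^2/\det\Gamma)$ primitive points.

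\begin{lemma}\label{latticelemma}
Let $f$ be a function on $\RR^n$ supported in a ball of radius $O(1)$, with $|f|\le1$ and Lipschitz constant at most $H$, where $H\ge1$. Then
\[
\sum_{v\in v_0+\Gamma}f(v)=\frac1{\det\Gamma}\int f+O\Big(H\prod_{j<n}(1+\lambda_j^{-1})\Big).
\]
\end{lemma}
\begin{proof}
If $\lambda_n>1$, the sum and the main term are both covered by the error term. Otherwise $\Gamma$ has a fundamental domain of diameter $O(\lambda_n)$, and the error is $\ll H\lambda_n/\det\Gamma$.
\end{proof}

\subsection{A large sieve bound}
The next lemma is a case of the large sieve in \cite[Section 13]{hb}.

\begin{lemma}\label{largesieve}
Let $1\le Q\le Z/16$ and let $c_n$ be supported on $n\in\ZZ^3\cap[-Z,Z]^3$. Then
\[
\sum_{Q\le d<2Q}\ \sum_{\substack{h\in(\ZZ/d\ZZ)^3\\ (h_1,h_2,h_3,d)=1}}\Big|\sum_nc_ne\Big(\frac{h\cdot n}{d}\Big)\Big|^2\ll(Z^3+Q^2Z^2)\sum_n|c_n|^2 .
\]
\end{lemma}
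\begin{proof}
By the large sieve for well-spaced points it suffices to show that, for each $\xi\in\RR^3$, at most $O(1+Q^2/Z)$ of the fractions satisfy $|h/d-\xi|_\infty\le1/Z$. They give primitive points $(d,h)\in\ZZ^4$ in the convex body $|d|\le2Q$, $|h-d\xi|_\infty\le2Q/Z$. If the lattice points of this body lie on a line, at most two are primitive. Otherwise, dilating the body by $r=Z/(8Q)$ multiplies its number of lattice points by $\gg r^2$. The dilate has $O(Z)$ lattice points, since there $d$ determines $h$. Hence the body has $O(Z/r^2)=O(Q^2/Z)$ lattice points.
\end{proof}

\subsection{Hecke characters}\label{heckesec}
For an integer $q\ge1$, form the product of $K_\RR^\times$ and the group of fractional ideals coprime to $q$. Let $\GG_q$ be the quotient in which the ideal $(\gamma)$ is identified with the element $\gamma\in K_\RR^\times$ whenever $\gamma\equiv1$ modulo $q$, in the multiplicative sense. We write $[\fb]$ for the image of an ideal. The norm $\N$ extends to $\GG_q$ and has compact fibres.

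Let $\fc$ run over fixed representatives of the ideal classes. Let $\beta_0\ne0$ run over representatives of those classes in $\fc/q\fc$ for which $\beta_0\fc^{-1}$ is coprime to $q$. Put
\[
\iota_{\fc,\beta_0}(u):=[\beta_0\fc^{-1}]\,u/\beta_0\qquad(u\in K_\RR^\times).
\]
Then $\iota_{\fc,\beta_0}(\beta)=[\beta\fc^{-1}]$ for $\beta\equiv\beta_0\ (q\fc)$. Every point of $\GG_q$ has the form $\iota_{\fc,\beta_0}(u)$, where $\fc$ is unique and $(\beta_0\bmod q\fc,u)$ is unique up to multiplication by a unit. Fix a smooth function $\Upsilon\ge0$ on $K_\RR^\times$, invariant under positive scalars and compactly supported modulo them, with $\sum_{\upsilon\in\OO^\times}\Upsilon(\upsilon u)=1$. The Haar measure on $\GG_q$ is given by
\begin{equation}\label{haar}
\int_{\GG_q}\Phi=\sum_{\fc,\beta_0}\int\Upsilon(u)\Phi(\iota_{\fc,\beta_0}(u))\,d^\times u .
\end{equation}

The characters $\chi$ of $\GG_q$ are the unitary Hecke characters modulo $q$. The \emph{frequency} of $\chi$ is the linear form $\xi_\chi$ on $K_\RR$ with $\chi(\exp u)=e(\xi_\chi(u))$. We write $d\chi$ for the Plancherel measure. On the line $\{\N^{it}\}$ it is $\ll dt$. For $Z\ge1$ the set $|\xi_\chi|\le Z$ has measure $O(Z^3)$, by Plancherel's theorem for a bump function of width $\asymp1/Z$.

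\begin{lemma}\label{hecke}
Let $q\le\LL^A$ and let $\chi$ be a character of $\GG_q$.
\begin{enumerate}
\item[(i)] Suppose that $\chi$ is not of the form $\N^{it}$, that $|\xi_\chi|\le X^2$, and that $X^\eps\le M\le X^4$. Then
\[
\sum_{\N\fb\le M}\Lambda(\fb)\chi(\fb)\ll M\LL^{-A},\qquad\sum_{\N\fb\le M}\mu(\fb)\chi(\fb)\ll M\LL^{-A}.
\]
\item[(ii)] We have $L(1/2+it,\chi)\ll q^{O(1)}(1+|t|+|\xi_\chi|)^{1/2+\eps}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Coleman \cite{coleman}, in (i) the function $L(\sigma+it,\chi)$ has no zero with $|t|\le X$ and $\sigma\ge1-c\LL^{-2/3}(\log\LL)^{-1/3}$, except possibly for one coming from a real character. That zero is controlled by Siegel's theorem. The explicit formula gives the first bound, and does so for all $M\ge\exp(\LL^{9/10})$. The second follows by summing over the largest prime factor of $\fb$, as the ideals with no prime factor of norm above $\exp(\LL^{9/10})$ are negligible.

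Part (ii) is a weak form of S\"ohne's Weyl-type bound \cite[p.~227]{sohne} (see also the introduction of \cite{wu}). For a field of degree $n$ its exponent in the archimedean parameters is $n/6+\eps$.
\end{proof}

\section{Set-up}\label{setupsec}

\subsection{The sequence}
Write $F(x,y)=F(1,0)N_{K/\QQ}(x+y\theta)$ with $K=\QQ(\theta)$, and put
\[
\fd:=\OO+\theta\OO,\qquad V:=\QQ+\QQ\theta,\qquad V_\ZZ:=\ZZ+\ZZ\theta .
\]
By Gauss's lemma the integral ideal $(x+y\theta)\fd^{-1}$ has norm $|F(x,y)|$. Fix a smooth $w_0$ with $0\le w_0\le\one_{[1,2]}$ and $(\int w_0)^2>0.9$, and define
\[
\A(\fn):=\sum_{(x+y\theta)\fd^{-1}=\fn}w_0\Big(\frac xX\Big)w_0\Big(\frac{y-sx}Y\Big),\qquad\XX:=XY\Big(\int w_0\Big)^2 .
\]
This sequence is supported on $\N\fn\asymp X^3$.

Call $\fn$ \emph{exceptional} if it is divisible by a rational prime $p\ge W^{1/3}$, or by a prime ideal of degree greater than one above such a prime. In either case $p\mid(x,y)$. Hence
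\begin{equation}\label{exceptional}
\sum_{\fn\text{ exceptional}}\A(\fn)\ll\sum_{W^{1/3}\le p\le2X}\frac Xp\Big(\frac Yp+1\Big)\ll XYW^{-1/3}.
\end{equation}

Let $\ell:K\to\QQ$ be a linear form with kernel $V$, and let $\fe$ be the fractional ideal $\{u:\ell(u\OO)\subseteq\ZZ\}$. We scale $\ell$ so that $\ff:=\fd\fe^{-1}$ is integral and primitive, and we put $q_0:=[V\cap\fe:V_\ZZ]$. The dual of a fractional ideal $\fc$ for the pairing $\ell(\alpha\beta)$ is $\fc^*:=\fe\fc^{-1}$. If the integral ideal $\fm$ has content $j$, then $\ell(\fm\fe)=j\ZZ$, and therefore
\begin{equation}\label{index}
[V\cap\fe:V\cap\fm\fe]=\N\fm/j.
\end{equation}

\subsection{A norm adapted to the sector}
Put $g:=1+s\theta\in K_\RR^\times$ and $\vartheta:=\theta/g$. Then $1,\vartheta,\vartheta^2$ is a basis of $K_\RR$ which depends continuously on $s\in J$. We write
\[
u=u_0+u_1\delta\vartheta+u_2\delta^2\vartheta^2,\qquad\|u\|:=(u_0^2+u_1^2+u_2^2)^{1/2},
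\]
and call $u_0,u_1,u_2$ the coordinates of $u$. The unit ball of $\|\cdot\|$ has volume $\asymp\delta^3$. Since $(\delta\vartheta)^3$ has coordinates $O(\delta)$, multiplication has bounded structure constants in these coordinates. Thus
\begin{equation}\label{submult}
|u|\ll\|u\|,\qquad\|uv\|\ll\|u\|\|v\|,\qquad\N u=|u_0|^3+O(\delta\|u\|^3).
\end{equation}
By Cramer's rule, $\|u^{-1}\|\ll1$ if $\|u\|\ll1$ and $\N u\gg1$. The bilinear form $(uv)_2$ has a bounded matrix of determinant $-1$. As $\ell(g)=\ell(g\vartheta)=0$, we have
\begin{equation}\label{ell}
\ell(gu)=c_1\delta^2u_2,\qquad|c_1|\asymp1.
\end{equation}

The element $u=(x+y\theta)/(gX)$ has coordinates $(x/X,(y-sx)/Y,0)$. Accordingly, we put $\widetilde w(u):=w_0(u_0)w_0(u_1)$, and for $\gamma\in K$ we define
\[
w(\gamma):=\one_{\gamma\in V}\ \widetilde w\big(\gamma/(gX)\big).
\]
We regard lattices in $V$ as lattices in $\RR^2$ by means of the first two coordinates of $\gamma/(gX)$. Then $V_\ZZ$ has determinant $1/(XY)$, and by \eqref{index}
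\begin{equation}\label{det}
\det(V\cap\fm\fe)=\frac{\N\fm}{jq_0XY}\qquad\text{if $\fm$ has content $j$.}
\end{equation}

\subsection{Blocks}
Fix a fractional ideal $\fc$. For $t\in\Omega$, the lattice $\delta t^{-1}\fc$ has determinant $\asymp1$ with respect to $\|\cdot\|$. Let $\lambda_j(t)$ be its successive minima, and define its \emph{distortion} by
\[
\Delta(t):=1+\lambda_1(t)^{-1}+\lambda_3(t).
\]

\begin{lemma}\label{blocks}
We have $\int_\Omega\Delta(t)^3\,d^\times t\ll\LL^4$. For every $r>0$, the number of non-zero $\beta\in\fc$ with $\|\delta\beta/t\|\le r$ is $\ll\Delta(t)(r+r^3)$.
\end{lemma}
\begin{proof}
Let $H\ge1$. If $\lambda_1(t)<1/H$, then $\|\beta/t\|<1/(\delta H)$ for some non-zero $\beta\in\fc$. By \eqref{submult} this forces $|\beta|\ll1/\delta$ and $H\ll1/\delta$. For a given $\beta$, it places $t^{-1}$ in a set of Lebesgue measure $\ll H^{-3}/\N\beta$. A principal ideal contained in $\fc$ has $O(\LL^2)$ generators with $|\beta|\le X$, so summing over $\beta$ gives
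\[
\operatorname{meas}\{t\in\Omega:\lambda_1(t)<1/H\}\ll H^{-3}\LL^3 .
\]
Hence $\int_\Omega\lambda_1^{-3}\ll\LL^4$. By \eqref{ell}, the dual of $\delta t^{-1}\fc$ for the form $(uv)_2$ is $\delta t'^{-1}\fc^*$ with $t'=g/(c_1t)$. The same bound for $\fc^*$ therefore gives $\int_\Omega\lambda_3^3\ll\LL^4$.

For the second claim we may assume that $r\ge\lambda_1$. The number of points is then $\ll r/\lambda_1+r^2/(\lambda_1\lambda_2)+r^3$, and $1/(\lambda_1\lambda_2)\asymp\lambda_3$.
\end{proof}

Let $\psi\ge0$ be a smooth function of the coordinates, with bounded derivatives, supported on $\|v-1\|\le1/2$, and with $\int\psi(v)\,d^\times v=\delta^3$. We divide sums over $\beta\in R\Omega$ into blocks by the identity
\begin{equation}\label{partition}
1=\delta^{-3}\int\psi\Big(\frac{\beta}{Rt}\Big)\,d^\times t ,
\end{equation}
in which $t$ is confined to a fixed compact set.

\section{Type I information}\label{typeisec}

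For an integral ideal $\fm$ let $\lambda(\fm)$ be the least value of $\|\gamma/g\|$ for non-zero $\gamma\in V\cap\fm\fe$, and put
\[
E(\fm):=1+X/\lambda(\fm).
\]
For any finite-index sublattice of $V\cap\fm\fe$, the error term in Lemma \ref{latticelemma} is $O(HE(\fm))$. We sum these errors by the method of Daniel \cite{daniel}.

\begin{lemma}\label{Elemma}
We have $\sum_{\N\fm\ll X^{1-\eps}Y}E(\fm)\ll X^{1-\eps/3}Y$.
\end{lemma}
\begin{proof}
Let $D=X^{1-\eps}Y$. Always $\lambda(\fm)\gg1$, and the ideals with $\lambda(\fm)>X$ contribute $O(D)$. For $1\ll r\le X$ there are $O(r+\delta r^2)$ elements $\gamma\in V\cap\fe$ with $\|\gamma/g\|\le r$. By the divisor bound, the number of $\fm$ with $\lambda(\fm)\le r$ is
\[
\ll X^{o(1)}\min(D,r+\delta r^2)\ll X^{o(1)}r(1+\sqrt{\delta D}).
\]
Summing dyadically over $r$ gives $D+X^{1+o(1)}(1+\sqrt{\delta D})$, and $\sqrt{\delta D}=X^{-\eps/2}Y$.
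\end{proof}

Let $c_K$ be the residue of $\zeta_K$ at $1$, and put
\[
V_F(z):=\prod_{p<z}\Big(1-\frac{\nu(p)}{p^2}\Big),\qquad V_K(z):=c_K\prod_{\fp\mid P(z)}\Big(1-\frac1{\N\fp}\Big).
\]
By Mertens' theorem for $\QQ$ and for $K$, we have $V_F(z)\sim\fS V_K(z)\asymp1/\log z$.

\begin{prop}[Type I information]\label{typei}
Let $W\le z\le X^{\eps/1000}$, and let $c(\fm)$ be bounded and supported on primitive $z$-rough ideals with $\N\fm\le X^{1-\eps}Y$. Then
\[
\sum_\fm c(\fm)\sum_{\fb\ z\text{-rough}}\A(\fm\fb)=\XX V_F(z)\sum_\fm\frac{c(\fm)+O\big(e^{-\eps\LL/(20\log z)}|c(\fm)|\big)}{\N\fm}+O(X^{1-\eps/10}Y).
\]
\end{prop}
\begin{proof}
As $\fm$ is coprime to $q_0\N\ff$, it follows from \eqref{index} that $\Gamma:=V_\ZZ\cap\fm\fd=V_\ZZ\cap\fm\fe$ has index $\N\fm$ in $V_\ZZ$. This index is coprime to any $d\mid P(z)$, so the condition $d\mid F(x,y)$ selects $\nu(d)$ cosets of $d\Gamma$ in $\Gamma$. By Lemma \ref{latticelemma},
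\[
\sum_{\fm\mid\fn,\ d\mid\N\fn}\A(\fn)=\frac{\nu(d)}{d^2}\frac{\XX}{\N\fm}+O(d^2E(\fm)).
\]
We apply the fundamental lemma of the sieve \cite[Chapter 6]{odc} with level $X^{\eps/20}$, and sum the remainders by Lemma \ref{Elemma}.
\end{proof}

\section{Type II information: preliminaries}\label{prelimsec}

One of the two coefficients in a Type II sum must oscillate. The following condition says that it does so in most blocks and in all progressions to small moduli.

\begin{definition}\label{balanceddef}
A \emph{test function at scale $R$} is a function $\varphi$ on $K_\RR$, supported on $R\Omega$, such that $|\varphi|\le1$ and
\[
|\varphi(uv)-\varphi(u)|\le\LL^A\|v-1\|\qquad\text{for all }u,v.
\]
A function $b$ on a fractional ideal $\fc$ is \emph{balanced at scale $R$} if, for every $A$ and $\Omega$,
\[
\sum_{\beta\equiv\beta_0\,(q\fc)}b(\beta)\varphi(\beta)\ll R^3\LL^{-A}
\]
for all such $\varphi$, all $q\le\LL^A$ and all $\beta_0\in\fc$. A function $f$ on integral ideals is balanced at scale $R$ if $\beta\mapsto f(\beta\fc^{-1})$ is so for every fixed $\fc$.
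\end{definition}

A balanced function stays balanced if it is restricted to a residue class to a fixed modulus. By \eqref{submult}, the same holds if it is multiplied by a fixed smooth function of $\beta/R\in K_\RR^\times$.

\begin{prop}[Type II information]\label{typeii}
Suppose that
\begin{equation}\label{range}
X^{1+\kappa+\eps}\le R^3\le X^{3/2-\eps}.
\end{equation}
Let $f,f'$ be bounded functions supported on primitive $W$-rough ideals, and fix $\varphi_0\in C_c^\infty(0,\infty)$. If $f$ is balanced at scale $R$, or if $f'$ is balanced at scale $X/R$, then
\[
\sum_{\fa,\fb}f'(\fa)f(\fb)\varphi_0(\N\fb/R^3)\A(\fa\fb)\ll XY\LL^{-A}.
\]
\end{prop}

We deduce this from a statement about elements of $K$.

\begin{prop}\label{elements}
Assume \eqref{range} and fix $\fc$. Let $a$ and $b$ be bounded functions, supported on the primitive vectors of $\fc^*$ in $(X/R)\Omega$ and on the primitive vectors of $\fc$ in $R\Omega$, respectively. If $a$ is balanced at scale $X/R$, or if $b$ is balanced at scale $R$, then
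\[
S(a,b):=\sum_{\alpha,\beta}a(\alpha)b(\beta)w(\alpha\beta)\ll XY\LL^{-A}.
\]
\end{prop}

\begin{proof}[Deduction of Proposition \ref{typeii}]
Split the sum according to the class of $\fb$. Write $\fb=\beta\fc^{-1}$, with weight $\Upsilon(\beta)$, and put $\alpha=(x+y\theta)/\beta$. Then $\alpha\in\fc^{-1}\fd\subseteq\fc^*$ and $\fa=\alpha\fc\fd^{-1}$. We have $\beta\in R\Omega$, and hence $\alpha\in(X/R)\Omega$, so we may insert a smooth cutoff in $\alpha R/X$.

The vector $\beta$ is primitive in $\fc$ because $\fb$ is primitive. The vector $\alpha$ is primitive in $\fc^*$ because $\alpha\fc\fe^{-1}=\fa\ff$ is a product of primitive ideals with coprime norms. For $\alpha\beta\in V$, the condition $\alpha\beta\in V_\ZZ$ is equivalent to $\alpha\beta\in V_\ZZ+q_0\fe$, so it depends only on $\alpha$ and $\beta$ modulo $q_0$. We are left with $O(1)$ sums $S(a,b)$.

If $f$ is balanced then so is $b$. If $f'$ is balanced then so is $a$, since a class modulo $q\fc^*$ meets $\fc^{-1}\fd$ in at most $q^3$ classes modulo $q\fc^{-1}\fd$.
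\end{proof}

\section{Type II information: proof of Proposition \ref{elements}}\label{mainsec}

Put
\[
B:=\delta R,\qquad D_0:=\delta R^3/X,\qquad D_1:=XY/R^3.
\]
By \eqref{range} we have $D_0\ge X^\eps$ and $D_0/B=R^2/X\le X^{-2\eps/3}$. Also $R^3\le(X/R)^3\le X^{1-\eps}Y$, so Lemma \ref{Elemma} applies to both variables. Note that an ideal has $O(1)$ generators in $R\Omega$, and likewise in $(X/R)\Omega$.

\subsection{Counting neighbours}\label{neighbours}
Let $\alpha\in\fc^*\cap(X/R)\Omega$ have content $j$, and let $\Gamma_\alpha:=\{\beta\in\fc:\ell(\alpha\beta)=0\}$. By \eqref{det}, the lattice $\alpha\Gamma_\alpha=V\cap\alpha\fc$ has determinant $\asymp1/(jD_0)$. The support of $w$ consists of vectors of length $\asymp1$ in $\RR^2$. Hence the vectors $\beta\in\fc$ with $w(\alpha\beta)\ne0$ have the following properties.
\begin{enumerate}
\item[(a)] There are $O(jD_0)$ primitive ones.
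\item[(b)] Two independent ones span a sublattice of $\Gamma_\alpha$ of index $O(jD_0)$.
\item[(c)] Given a primitive one $\beta_1$, there are $O(1)$ choices of $\beta_2$ for each value of this index.
\end{enumerate}
In the other direction, if $\beta\in\fc\cap R\Omega$ has content $j$, then \eqref{det} gives
\begin{equation}\label{degree}
\#\{\alpha\in\fc^*:w(\alpha\beta)\ne0\}\ll jD_1+E(\beta\fc^{-1}).
\end{equation}

\subsection{Cauchy--Schwarz}
Until Section \ref{duality} we assume that $b$ is balanced. We have $|S(a,b)|^2\ll(X/R)^3U$, where
\[
U:=\sum_{\alpha\in\fc^*\text{ primitive}}\Big|\sum_\beta b(\beta)w(\alpha\beta)\Big|^2 .
\]
Put
\[
U_0:=(X/R)^3D_0^2=XYD_0=\delta^{-3}B^6/D_0 .
\]
Since $(X/R)^3U_0=(XY)^2$, it suffices to show that for every fixed power $H$ of $\LL$
\begin{equation}\label{Uclaim}
U\ll U_0\LL^4/H .
\end{equation}

Let $\det$ be the determinant with respect to a $\ZZ$-basis of $\fc$, and define the cross product by
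\[
\ell((\beta_1\times\beta_2)u)=\det(\beta_1,\beta_2,u)\qquad(u\in K_\RR).
\]
For $\beta_1,\beta_2\in\fc$ it lies in $\fc^*$. If $\beta_1,\beta_2\in\Gamma_\alpha$ are independent, then its content is the index of $\ZZ\beta_1+\ZZ\beta_2$ in $\Gamma_\alpha$.

We expand the square in $U$ and remove three sets of terms.

\emph{Small cross products.} The terms with $\beta_1=\pm\beta_2$ contribute $O(U_0/D_0)$ by (a). In the other terms $\alpha=\pm(\beta_1\times\beta_2)/D$, where $D$ is the content of $\beta_1\times\beta_2$. By (b) we have $D\le CD_0$ for a constant $C$. By (a) and (c), the terms with $D\le D_0/H$ contribute $O(U_0/H)$. From now on
\begin{equation}\label{Drange}
D_0/H<D\le CD_0 .
\end{equation}

\emph{Distorted blocks.} Insert \eqref{partition} for $\beta_1$. By (a), \eqref{degree} and Lemmas \ref{blocks} and \ref{Elemma}, the part with $\Delta(t)>H$ is
\[
\ll D_0\Big(D_1\delta^{-3}B^3\int_{\Delta(t)>H}\Delta(t)\,d^\times t+X^{1-\eps/3}Y\Big)\ll U_0\LL^4/H^2 .
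\]

\emph{Large contents.} Detect the condition that $\beta_1\times\beta_2$ has content exactly $D$ by the sum $\sum_m\mu(m)\one_{Dm\mid\beta_1\times\beta_2}$. In a term with $m>H$, the content $j$ of $\alpha=\pm(\beta_1\times\beta_2)/D$ is a multiple of $m$, and $\beta_1,\beta_2$ span a sublattice of index $Dj$ in $\Gamma_\alpha$. There are $O((X/(Rj))^3)$ such $\alpha$. By (a) and (c), each has $O(jD_0^2)$ triples $(\beta_1,\beta_2,D)$. So these terms contribute
\[
\ll U_0\sum_{j>H}\tau(j)j^{-2}\ll U_0\LL/H .
\]

To describe what remains, write $\beta_i=Rtv_i$. Define $v_1\boxtimes v_2$ by requiring $((v_1\boxtimes v_2)u)_2$ to be the determinant of the coordinates of $v_1,v_2,u$. This is a bilinear map with bounded coefficients. By \eqref{ell},
\[
\frac{(\beta_1\times\beta_2)\beta_i}{gX}=c_2(t)D_0\,(v_1\boxtimes v_2)v_i,\qquad|c_2(t)|\asymp1.
\]
Therefore $U=U_1+O(U_0\LL^4/H)$, where
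\begin{equation}\label{U1}
U_1=\delta^{-3}\int_{\Delta(t)\le H}\sum_{\pm,\,D}\sum_{m\le H}\mu(m)\sum_{Dm\mid\beta_1\times\beta_2}b(\beta_1)\overline{b(\beta_2)}\,G(v_1,v_2)\,d^\times t
\end{equation}
and
\[
G(v_1,v_2):=\psi(v_1)\widetilde w(z_1)\widetilde w(z_2),\qquad z_i:=\pm c_2(t)\frac{D_0}D(v_1\boxtimes v_2)v_i .
\]

\subsection{Separating the variables}
Regard $G$ as a function of the six coordinates of $v_1,v_2$. The last coordinate of $z_i$ vanishes identically, so on the support of $G$ we have $\|z_i\|\ll1$ and $\N z_i\asymp1$. Also $v_2=v_1z_2/z_1$. By \eqref{submult}, both $v_i$ then satisfy $\|v_i\|\ll1$ and $|(v_i)_0|\gg1$. Let $\psi_1$ be a smooth function of the coordinates which equals $1$ on this set and is supported on a slightly larger set of the same kind. By \eqref{Drange}, the derivatives of $G$ of order $n$ are $O(H^n)$. Hence
\[
G(v_1,v_2)=\psi_1(v_1)\psi_1(v_2)\iint\widehat G(\xi_1,\xi_2)e(\xi_1\cdot v_1-\xi_2\cdot v_2)\,d\xi_1d\xi_2,
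\]
where $\widehat G\ll(1+|\xi_1|/H)^{-10}(1+|\xi_2|/H)^{-10}$ uniformly in $t$ and $D$. For $h\in\fc^*$ put
\[
S_{t,\xi}(h/d):=\sum_\beta b(\beta)\,\psi_1\Big(\frac\beta{Rt}\Big)e\Big(\xi\cdot\frac\beta{Rt}+\frac{\ell(h\beta)}d\Big).
\]

Let $q=Dm$. As $\beta_1,\beta_2$ are primitive, we have $q\mid\beta_1\times\beta_2$ if and only if $\beta_2\equiv n\beta_1\ (q\fc)$ for some $n\in(\ZZ/q\ZZ)^\times$, which is then unique. We detect this congruence with additive characters. For given $\xi_1,\xi_2$, the sum over $\beta_1,\beta_2$ becomes
\[
\frac1{q^3}\sum_n\sum_{h\in\fc^*/q\fc^*}S_{t,\xi_1}(nh/q)\overline{S_{t,\xi_2}(h/q)}\ll\frac1{q^2}\sum_{i=1}^2\sum_{h\in\fc^*/q\fc^*}|S_{t,\xi_i}(h/q)|^2 .
\]
Now reduce the fractions to lowest terms. A denominator $d$ occurs with total weight
\[
\sum_{D,m:\ d\mid Dm}(Dm)^{-2}\ll\frac{H^2}{D_0^2}\sum_{m\le H}\frac1{m^2}\cdot\frac{D_0m}d\ll\frac{H^3}{D_0d}.
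\]
It follows that
\begin{equation}\label{U1bound}
U_1\ll\frac{H^6U_0}{B^6}\int_{\RR^3}\Big(1+\frac{|\xi|}H\Big)^{-10}\int_{\Delta(t)\le H}\sum_{d\le CHD_0}\frac1d\sideset{}{^*}\sum_{h\,(d)}|S_{t,\xi}(h/d)|^2\,d^\times t\,d\xi ,
\end{equation}
where $h$ runs over the elements of order $d$ in $\fc^*/d\fc^*$.

\subsection{Large denominators}
Let $\Delta(t)\le H$. The vectors in $S_{t,\xi}$ satisfy $\|\delta\beta/t\|\ll B$. So in a reduced basis of $\delta t^{-1}\fc$ their coefficients are at most $Z\asymp HB$. By Lemma \ref{largesieve},
\[
\sum_{Q\le d<2Q}\frac1d\sideset{}{^*}\sum_{h\,(d)}|S_{t,\xi}(h/d)|^2\ll H^6B^6\Big(\frac1Q+\frac Q{HB}\Big)\qquad(1\le Q\le CHD_0).
\]
Put $Q_0:=H^{16}$. The part of \eqref{U1bound} with $d>Q_0$ is $\ll H^{15}(Q_0^{-1}+D_0/B)U_0$. The part with $|\xi|>Q_0$ is $\ll H^{22}Q_0^{-7}U_0$. Both are $O(U_0/H)$.

\subsection{Small denominators}
Let $d,|\xi|\le Q_0$. For a suitable function $\varsigma$ with $|\varsigma|\le1$,
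\[
\int_\Omega|S_{t,\xi}(h/d)|\,d^\times t=\delta^3\sum_\beta b(\beta)e\Big(\frac{\ell(h\beta)}d\Big)\varphi(\beta),
\]
where
\[
\varphi(u):=\delta^{-3}\int_\Omega\varsigma(t)\psi_1\Big(\frac u{Rt}\Big)e\Big(\xi\cdot\frac u{Rt}\Big)d^\times t .
\]
For each $u$ the integrand is supported on a set of measure $O(\delta^3)$. By \eqref{submult}, it changes by $O(Q_0\|v-1\|)$ when $u$ is replaced by $uv$. Thus $\varphi$ is a bounded multiple of a test function. Splitting $\beta$ into classes modulo $d$ and using that $b$ is balanced, we get
\[
\int_\Omega|S_{t,\xi}(h/d)|\,d^\times t\ll B^3\LL^{-A}\qquad\text{for every }A.
\]
By Lemma \ref{blocks} we also have $S_{t,\xi}\ll HB^3$ when $\Delta(t)\le H$. So the remaining part of \eqref{U1bound} is $\ll H^{O(1)}\LL^{-A}U_0$. This proves \eqref{Uclaim}, and with it the proposition when $b$ is balanced.

\subsection{Duality}\label{duality}
Now assume instead that $a$ is balanced, and put
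\[
b^*(\beta):=D_1^{-1}\sum_\alpha a(\alpha)w(\alpha\beta)\qquad(\beta\in\fc).
\]
This function is supported on a set $R\Omega$. We claim that it is balanced.

Let $\varphi,q,\beta_0$ be as in Definition \ref{balanceddef}. For primitive $\alpha$, the set of $\beta\in\Gamma_\alpha$ with $\beta\equiv\beta_0\ (q\fc)$ is a coset of $q\Gamma_\alpha$ if $q\mid\ell(\alpha\beta_0)$, and it is empty otherwise. Write $\fm=\alpha\fc\fe^{-1}$. By Lemma \ref{latticelemma} and \eqref{det},
\[
\sum_{\beta\equiv\beta_0\,(q\fc)}\varphi(\beta)w(\alpha\beta)=\one_{q\mid\ell(\alpha\beta_0)}\frac{q_0XY}{q^2\N\fm}\int_{u_2=0}\widetilde w(u)\varphi\Big(\frac{gXu}\alpha\Big)du_0\,du_1+O(\LL^AE(\fm)).
\]
By \eqref{submult}, the integral multiplied by $(X/R)^3/\N\alpha$ is a bounded multiple of a test function of $\alpha$ at scale $X/R$. We sum against $a(\alpha)$, splitting $\alpha$ into classes modulo $q$. The main terms give $O(XY\LL^{-A'})$ for every $A'$, and so do the errors, by Lemma \ref{Elemma}. Since $XY/D_1=R^3$, the claim follows.

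The restriction of $b^*$ to primitive vectors is balanced too. To see this, insert $\sum_{n\mid\beta}\mu(n)$, and let $H$ be any power of $\LL$. The terms with $n\le H$ are covered by the claim. By \eqref{degree} and Lemma \ref{Elemma}, the others contribute
\[
\ll\sum_{j>H}\tau(j)j(R/j)^3+R^3X^{-\eps/4}\ll R^3\LL/H .
\]

Finally, let $b_1(\beta):=\overline{b^*(\beta)}$ if $\beta$ is primitive and $E(\beta\fc^{-1})\le D_1$, and $b_1(\beta):=0$ otherwise. By \eqref{degree}, $b_1$ is bounded. The sum of $|b^*|$ over the omitted primitive vectors is $O(R^3X^{-\eps/3})$, so $b_1$ is balanced. The case already proved gives
\[
D_1\sum_\beta|b_1(\beta)|^2=S(a,b_1)\ll XY\LL^{-2A}.
\]
By Cauchy--Schwarz we get $S(a,b)\ll D_1\sum_{\beta\text{ primitive}}|b^*(\beta)|\ll XY\LL^{-A}$. \qed

\section{Type II information: the coefficients}\label{coeffsec}

To produce balanced functions we separate their dependence on the norm from the rest. In this section $R\ll X$.

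\begin{definition}\label{uniformdef}
A function $f$ on integral ideals is \emph{uniform at scale $R$} if, for every $A$,
\[
\sum_{(\fb,q)=1}f(\fb)\Phi([\fb])\ll R^3\LL^{-A}
\]
whenever $q\le\LL^A$ and $\Phi$ is a function on $\GG_q$ with the following properties. It is supported on $\N x\asymp R^3$, it has mean zero on every fibre of $\N$, and
\[
|\Phi|\le1,\qquad|\Phi(xv)-\Phi(x)|\le\LL^A\|v-1\|\qquad(v\in K_\RR^\times).
\]
\end{definition}

Uniformity is preserved on multiplying $f$ by a bounded Lipschitz function of $\log\N\fb$, because this factor can be absorbed into $\Phi$.

\begin{lemma}\label{uniformbalanced}
Let $f$ be supported on $W$-rough ideals and uniform at scale $R$. Suppose that $\sum_{\N\fb\le M}f(\fb)\ll R^3\LL^{-A}$ for $M\ll R^3$ and every $A$. Then $f$ is balanced at scale $R$.
\end{lemma}
\begin{proof}
Let $\fc,\varphi,q,\beta_0$ be as in Definition \ref{balanceddef}. We may assume that $\beta_0\fc^{-1}$ is coprime to $q$, since otherwise the sum vanishes, and we take $\fc$ as one of the class representatives. Define
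\[
\Phi(\iota_{\fc,\beta_1}(u)):=\sum_{\upsilon\in\OO^\times,\ \upsilon\beta_1\equiv\beta_0\,(q\fc)}\varphi(\upsilon u),
\]
and put $\Phi=0$ on the other ideal classes. This sum has $O(1)$ non-zero terms, and the sum in Definition \ref{balanceddef} equals $\sum f(\fb)\Phi([\fb])$. Let $\Phi_0$ be the average of $\Phi$ over the fibres of $\N$. Uniformity handles $\Phi-\Phi_0$, and partial summation handles $\Phi_0$.
\end{proof}

\begin{lemma}\label{smoothuniform}
Let $R\ge X^\eps/\delta$. If $c$ is divisor-bounded and supported on norms at most $X^\eps$, then $c*1$ and $c*\log\N$ are uniform at scale $R$. The indicator function of the $W$-rough ideals is also uniform at scale $R$.
\end{lemma}
\begin{proof}
First consider the function $1$, and put $B=\delta R$. We have
\[
\sum_{(\fb,q)=1}\Phi([\fb])=\sum_{\fc,\beta_0}\ \sum_{\beta\equiv\beta_0\,(q\fc)}\varphi(\beta),\qquad\varphi:=\Upsilon\cdot(\Phi\circ\iota_{\fc,\beta_0}).
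\]
Insert \eqref{partition}, and apply Lemma \ref{latticelemma} to the function $v\mapsto\psi(v)\varphi(Rtv)$ and the lattice $(q/B)\delta t^{-1}\fc$. The error is $O(\LL^A\Delta(t)B^2)$. By Lemma \ref{blocks} the inner sum above is therefore
\[
\frac1{q^3\operatorname{covol}(\fc)}\int\varphi(u)\,du+O(R^3\LL^{A+4}/B).
\]
By \eqref{haar}, the main terms add up to a multiple of $\int_{\GG_q}\Phi(x)\N x\,dx=0$. So $1$ is uniform whenever $B$ exceeds a fixed positive power of $X$. The claims about $c$ follow by applying this at the scales $R/(\N\fm)^{1/3}$ to the functions $\Phi([\fm]\,\cdot)$.

For the last claim we use Brun's pure sieve. Let $r=\lfloor(\log\LL)^{3/2}\rfloor$, and let $c$ be $\mu$ restricted to the divisors of $P(W)$ with at most $r$ prime factors. These have norm $X^{o(1)}$. On norms $\ll R^3$, the $\ell^1$ distance from $c*1$ to the indicator function is
\[
\ll R^3(\log\LL+O(1))^{r+1}/(r+1)!\ll R^3\LL^{-A}.\qedhere
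\]
\end{proof}

We say that a function $f$ supported on $\N\fb\sim M$ \emph{oscillates} if
\[
\widehat f(\chi):=\sum_\fb f(\fb)\chi(\fb)\ll M\LL^{-A}
\]
for every $A$ and all characters $\chi$ as in Lemma \ref{hecke}(i).

\begin{lemma}\label{bilinear}
Let $f_1,f_2$ be divisor-bounded and supported on norms $\sim M_1$ and $\sim M_2$, where $M_1M_2\asymp R^3$. Then $f_1*f_2$ is uniform at scale $R$ in each of the following cases.
\begin{enumerate}
\item[(i)] $f_1$ oscillates and $M_2\gg T$.
\item[(ii)] $f_1$ and $f_2$ both oscillate and $M_1M_2\ge T^{5/3}X^\eps$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Smoothing.} Let $\Phi$ be as in Definition \ref{uniformdef}, and let $H$ be a large power of $\LL$. Fix a smooth probability density $\Theta_0$ supported in the unit ball of $\RR^3$. Let $\Theta$ be the density on $\GG_q$ of $\exp(u/H)$, where the coordinates of $u$ have density $\Theta_0$. Then $\Theta\ll H^3T$, it is supported on $\|v-1\|\ll1/H$, and
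\begin{equation}\label{Thetahat}
\widehat\Theta(\chi)=\widehat\Theta_0\big(\xi_\chi(1)/H,\ \delta\xi_\chi(\vartheta)/H,\ \delta^2\xi_\chi(\vartheta^2)/H\big).
\end{equation}
Write $(f*\Theta)(x)=\sum_{(\fb,q)=1}f(\fb)\Theta(x/[\fb])$. The sum to be estimated equals
\[
\int_{\GG_q}(f_1*f_2*\Theta)\,\Phi+O(R^3\LL^{A+O(1)}/H).
\]
The Fourier transform of $\Phi$ vanishes at the characters $\N^{it}$, and $\int|\Phi|^2\ll q^3$. By Plancherel's theorem it therefore suffices to prove, for every $A'$, that
\begin{equation}\label{meansquare}
\int_{\chi\ne\N^{it}}|\widehat f_1\widehat f_2\widehat\Theta|^2\,d\chi\ll(M_1M_2)^2\LL^{-A'}.
\end{equation}
Below, the exponents in $\LL^{O(1)}$ may depend on $A$ and on the exponent of $H$, but not on $A'$.

\emph{A mean value estimate.} Let $R_i=M_i^{1/3}$ and $B_i=\delta R_i$. The support of $f_i*\Theta$ is covered by $O(q^3)$ sets $\iota_{\fc,\beta_0}(R_i\Omega)$, and
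\[
(f_i*\Theta)(\iota_{\fc,\beta_0}(R_it))\ll H^3T\sum_{\|\delta\beta/t\|\le2B_i}|f_i(\beta\fc^{-1})|.
\]
Let $n(t)$ be the number of non-zero terms on the right. By H\"older's inequality, the square of the sum is at most $n(t)^{3/2}(\sum|f_i|^4)^{1/2}$. By Lemma \ref{blocks} we have $\int n(t)^3\,d^\times t\ll\LL^4(B_i+B_i^3)^3$. Each $\beta$ occurs for a set of $t$ of measure $O(\delta^3)$, so $\int\sum|f_i|^4\,d^\times t\ll\LL^{O(1)}B_i^3$. Cauchy--Schwarz and Plancherel now give
\begin{equation}\label{mvt}
\int|\widehat f_i\widehat\Theta|^2\,d\chi\ll\LL^{O(1)}T^2(B_i^3+B_i^6)=\LL^{O(1)}M_i^2(1+T/M_i).
\end{equation}

Let $\eta=\eps/20$. By \eqref{Thetahat}, we may restrict \eqref{meansquare} to
\begin{equation}\label{box}
|\xi_\chi(\vartheta^n)|\le X^\eta\delta^{-n}\qquad(n=0,1,2).
\end{equation}
Case (i) follows from \eqref{mvt} for $f_2$ and the oscillation of $f_1$. In case (ii) we may therefore assume that $M_1,M_2<T$. Put $Z=M_1M_2$.

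\emph{Large values.} The characters with $|\widehat f_i|\le X^{-10}M_i$ for some $i$ make a negligible contribution. Divide the others into $O(\LL^2)$ sets $\mathcal E$ on which $|\widehat f_i|\sim V_iM_i$ for $i=1,2$. By oscillation, $V_1$ and $V_2$ are smaller than any fixed negative power of $\LL$. Put $m=\int_{\mathcal E}|\widehat\Theta|^2\,d\chi$, and suppose for a contradiction that
\begin{equation}\label{suppose}
mV_1^2V_2^2\ge\LL^{-A'-2}.
\end{equation}
Let $\{i,j\}=\{1,2\}$. By \eqref{mvt} we have $mV_i^2\ll\LL^{O(1)}T/M_i$, and hence
\begin{equation}\label{Vlower}
V_j^2\ge X^{-\eta}M_i/T .
\end{equation}

We obtain an opposing bound by the Hal\'asz--Montgomery method with Huxley's subdivision \cite{huxley}. Put $U_i:=X^{-3\eta}V_i^4M_i$. By \eqref{Vlower} and $M_i<T$,
\[
U_i\ge X^{-5\eta}M_iM_j^2/T^2\ge X^{-5\eta}Z^2/T^3\ge X^\eta/\delta .
\]
So the box \eqref{box} is covered by $O(1+X^\eta T^{2/3}/U_i)$ cubes of side $U_i$. Let $\mathcal E'$ be the part of $\mathcal E$ with frequency in one cube, and let $m'$ be its measure. By duality and Cauchy--Schwarz,
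\[
(m'V_iM_i)^2\ll\LL^{O(1)}M_i\int_{\mathcal E'}\int_{\mathcal E'}\Big|\sum_\fb\chi\overline{\chi'}(\fb)e^{-\N\fb/M_i}\Big|\,d\chi\,d\chi' .
\]
We evaluate the inner sum by Mellin inversion and Lemma \ref{hecke}(ii). It is $O(X^\eta(M_iU_i)^{1/2})$, apart from a residue of size $O(M_i|\Gamma(1+it)|)$ when $\chi\overline{\chi'}=\N^{it}$. Thus
\[
m'V_i^2\ll\LL^{O(1)}\big(1+m'X^\eta(U_i/M_i)^{1/2}\big)=\LL^{O(1)}\big(1+X^{-\eta/2}m'V_i^2\big),
\]
and so $m'V_i^2\ll\LL^{O(1)}$. Summing over the cubes and using \eqref{suppose}, we find that
\[
\LL^{-A'-2}V_j^{-2}\le mV_i^2\ll\LL^{O(1)}\Big(1+\frac{X^{4\eta}T^{2/3}}{V_i^4M_i}\Big).
\]
Since $V_j$ is smaller than any power of $1/\LL$, the second term must dominate. Hence $V_i^4M_i\le X^{5\eta}V_j^2T^{2/3}$. Multiplying the two cases $i=1,2$, and then using \eqref{Vlower} twice, gives
\[
X^{-2\eta}Z^2/T^2\le V_1^2V_2^2Z\le X^{10\eta}T^{4/3}.
\]
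Thus $Z\le X^{6\eta}T^{5/3}$, contrary to (ii). So \eqref{suppose} fails for every $\mathcal E$, which proves \eqref{meansquare}.
\end{proof}

\section{Products of primes and proof of Theorem \ref{kthm}}\label{productsec}

Put $\sigma(\fa):=\log\N\fa/(3\LL)$. For $\sigma\in(0,1)^k$ and $S\subseteq\{1,\dots,k\}$ write $\sigma_S=\sum_{i\in S}\sigma_i$. Let $\mathcal U_k$ be the open set of those $\sigma$ for which some $S$ satisfies
\begin{equation}\label{good1}
\frac{1+\kappa}3<\sigma_S<\frac{2-\kappa}3,\qquad\sigma_S\ne\frac12,
\end{equation}
and also
\begin{equation}\label{good2}
\sigma_S>5\kappa/3\qquad\text{or}\qquad\sigma_S-\sigma_i>\kappa\ \text{ for some }i\in S.
\end{equation}

\begin{prop}\label{products}
Let $\Psi$ be continuous and compactly supported in $\mathcal U_k$. Then
\begin{multline*}
\sum_{\fp_1,\dots,\fp_k}\A(\fp_1\cdots\fp_k)\Psi(\sigma(\fp_1),\dots,\sigma(\fp_k))\\
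=\frac{\fS\XX}{3\LL}\bigg(\int_{\sigma_1+\dots+\sigma_k=1}\Psi(\sigma)\frac{d\sigma_1\cdots d\sigma_{k-1}}{\sigma_1\cdots\sigma_k}+o(1)\bigg).
\end{multline*}
\end{prop}
\begin{proof}
By a partition of unity, uniform approximation and the positivity of $\A$, we may assume that $\Psi=\prod\varphi_i(\sigma_i)$. Here the $\varphi_i$ are smooth, and one set $S$ satisfies \eqref{good1} and the same alternative in \eqref{good2} on the whole support. If $S=\{1,\dots,k\}$, both the sum and the integral vanish. Otherwise, let $f$ be the convolution over $i\in S$ of the functions $\fp\mapsto\varphi_i(\sigma(\fp))$ on prime ideals, and let $f'$ be the convolution over $i\notin S$. The sum in question is $\sum f'(\fa)f(\fb)\A(\fa\fb)$.

We first check that $f$ is uniform at each scale that meets its support. If $|S|\ge2$, write $f=f_1*f_2$, where $f_1$ is the factor belonging to one index $i$, and divide both factors dyadically. All the pieces oscillate, as we see by applying Lemma \ref{hecke}(i) to a single prime variable. Since $T=X^{3\kappa}$, the two alternatives in \eqref{good2} give cases (ii) and (i) of Lemma \ref{bilinear}.

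If $|S|=1$, then $\sigma_S>5\kappa/3$, and it suffices to treat $\Lambda$. We use Vaughan's identity
\[
\Lambda=\Lambda_\le+\mu_\le*\log\N-\mu_\le*\Lambda_\le*1+\Lambda_>*(\mu_>*1),
\]
with the truncations at a small power of $X$. The first term vanishes in our range. The next two are uniform by Lemma \ref{smoothuniform}. The last is uniform by Lemma \ref{bilinear}(ii), since the dyadic pieces of $\Lambda_>$ and $\mu_>*1$ oscillate by Lemma \ref{hecke}(i).

Next we subtract from $f$ an approximation that Type I information can handle, as is done in \cite{hb,merikoski}. Let $\rho$ be the additive convolution of the functions $\varphi_i(\sigma)/\sigma$ for $i\in S$, and put
\[
f^\#(\fb):=\frac{\rho(\sigma(\fb))}{3\LL\,V_K(W)}\,\one_{\fb\ W\text{-rough}} .
\]
This is bounded. It is uniform by Lemma \ref{smoothuniform}, as $\sigma_S>\kappa$. By the prime ideal theorem and the fundamental lemma respectively, the sums of $f$ and of $f^\#$ over $\N\fb\le M$ are both
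\[
\frac1{3\LL}\int_1^M\rho\Big(\frac{\log u}{3\LL}\Big)du+O(M\LL^{-A}).
\]
So $f-f^\#$ is balanced by Lemma \ref{uniformbalanced}. It remains so when restricted to primitive ideals, because only $O(M/W^2)$ imprimitive $W$-rough ideals have norm up to $M$.

Each $\fn$ has $O(1)$ divisors $\fa$ with $f'(\fa)\ne0$. By \eqref{exceptional} we may therefore insert or remove the conditions that $\fa$ and $\fb$ are primitive. Make a smooth dyadic partition of the norm of the smaller factor. By \eqref{good1}, Proposition \ref{typeii} applies to each part, and it allows us to replace $f$ by $f^\#$ with an error $O(XY\LL^{-2})$. We have $\rho(\sigma(\fb))=\rho(1-\sigma(\fa))+O(1/\LL)$, and only ideals with $\N\fa\le X^{1-\eps}Y$ occur. Proposition \ref{typei} with $z=W$ shows that the sum equals
\[
\frac{\XX V_F(W)}{3\LL\,V_K(W)}\bigg(\sum_\fa\frac{f'(\fa)\rho(1-\sigma(\fa))}{\N\fa}+o(1)\bigg).
\]
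The prime ideal theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kthm}]
Choose distinct positive $\sigma_i$ with sum $1$ such that $\sigma_1<1/2-\kappa$ and $\sigma_k$ is slightly less than $1/2$. Then $\sigma\in\mathcal U_k$, with $S=\{1,\dots,k-1\}$. For the second assertion, choose distinct $\sigma_i<2/k$ instead, and choose $S$ with $1/2<\sigma_S\le1/2+2/k$. This satisfies \eqref{good1} and \eqref{good2} for large $k$. Now apply Proposition \ref{products} with a non-negative $\Psi$ supported near $\sigma$. By \eqref{exceptional}, the terms in which some $\fp_i$ has degree greater than one are negligible.
\end{proof}

\section{Proof of Theorem \ref{mainthm}}\label{sievesec}

Let $\kappa<3/10$, so that $(2-\kappa)/3>17/30$ and $5\kappa/3<1/2$. We use Harman's sieve \cite{harman}, written as a single divisor sum in the manner of Ford and Maynard \cite{fm}.

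\subsection{The sieve}
Call $\fn$ \emph{splittable} if it has a divisor $\fm$ with $13/30\le\sigma(\fm)\le17/30$. Let $c(\fm)=\mu(\fm)$ if $\sigma(\fm)<13/30$ and $\fm$ has at most one prime factor with $\sigma(\fp)\ge2/15$. Let $c(\fm)=0$ otherwise, and put $\varrho:=c*1$.

Suppose that $\N\fn\asymp X^3$ and that $\fn$ is not splittable. If $\fn$ has a prime factor with $\sigma(\fp)<2/15$, then multiplication by $\fp$ cannot carry a divisor of $\fn$ across the interval $[13/30,17/30]$. The terms of $\varrho(\fn)$ then cancel in pairs, and $\varrho(\fn)=0$. If there is no such prime factor, then
\begin{equation}\label{rho}
\varrho(\fn)=1-\#\{\fp\mid\fn:\sigma(\fp)<13/30\}.
\end{equation}
In particular, for such $\fn$ we have $\varrho(\fn)=1$ if $\fn$ is prime, and $\varrho(\fn)\le0$ if it is composite.

We compare the normalized sequences
\[
\A'(\fn):=\frac{3\LL}{\fS\XX}\A(\fn),\qquad\B'(\fn):=\frac{3\LL}{X^3}\one_{\N\fn\sim X^3}.
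\]
Let $z=X^{3\eta}$ with $\eta>0$ small. For $\mathcal C\in\{\A',\B'\}$ write
\[
\Sigma(\mathcal C):=\sum_{\fn\ z\text{-rough}}\mathcal C(\fn)\varrho(\fn)=\Sigma_1(\mathcal C)+\Sigma_2(\mathcal C),
\]
where $\Sigma_1$ contains the splittable $\fn$ and $\Sigma_2$ the others. Then $\sum_\fp\A'(\fp)\ge\Sigma_2(\A')$.

For both sequences we have
\[
\Sigma(\mathcal C)=3\LL\,V_K(z)\sum_{\fm\ z\text{-rough}}\frac{c(\fm)}{\N\fm}+O(\eta^{-2}e^{-c_3/\eta})+o(1),
\]
where $c_3>0$ and the implied constant are independent of $\eta$. For $\A'$ this follows from Proposition \ref{typei} and \eqref{exceptional}. For $\B'$ it is the fundamental lemma.

We claim that $\Sigma_1(\A')=\Sigma_1(\B')+o(1)$. The $z$-rough $\fn$ have $O_\eta(1)$ prime factors, so $\varrho(\fn)\ll_\eta1$. Let $\eta'>0$ be small. The $z$-rough $\fn$ having a divisor with $|\sigma(\fm)-1/2|\le\eta'$ have total weight $O_\eta(\eta')+o(1)$ in $\A'$, by Proposition \ref{typei} and \eqref{exceptional}. The same is true in $\B'$.

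Every other splittable $\fn=\fp_1\cdots\fp_k$ has a divisor with $1/2+\eta'<\sigma(\fm)\le17/30+o(1)$. So its vector $(\sigma(\fp_i))_i$ lies in a fixed compact subset of $\mathcal U_k$. Apart from exceptional ideals, both $\varrho(\fn)$ and the conditions of summation are locally constant functions of this vector, away from finitely many hyperplanes. These meet $\sum\sigma_i=1$ in sets of measure zero. Hence Proposition \ref{products} for $\A'$, and the prime ideal theorem for $\B'$, give the same limit for these terms. Letting $\eta'\to0$ proves the claim.

By \eqref{rho} and the prime ideal theorem, $\Sigma_2(\B')\to1-I$, where in the variables $r_i=30\sigma_i$
\begin{equation}\label{loss}
I=\sum_{k=3}^7\frac1{k!}\int\big(\#\{i:r_i<13\}-1\big)\frac{30\,dr_1\cdots dr_{k-1}}{r_1\cdots r_k}.
\end{equation}
The integral is over $r_i\ge4$ with $\sum r_i=30$ and with no subsum in $[13,17]$. Letting $\eta\to0$, we conclude that
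\begin{equation}\label{lower}
\sum_\fp\A(\fp)\ge(1-I+o(1))\frac{\fS\XX}{3\LL}.
\end{equation}

\subsection{Bounding the integrals}
The function $1/(r_1\cdots r_k)$ is convex. So on a simplex its maximum is attained at a vertex, and its mean is at most the mean of its values at the vertices. We divide \eqref{loss} into six parts. In the first two some $r_i$ exceeds $17$, which forces $k\le4$. In the remaining four, all $r_i$ are less than $13$.

\emph{One large coordinate, $k=3$.} Let $r$ be the sum of the two small coordinates. By Chebyshev's inequality for oppositely monotone functions, this part is
\[
\int_8^{13}\frac{30\log(r/4-1)}{r(30-r)}\,dr\le\Big(\frac95\log\frac94-1\Big)\log\frac{143}{68}<0.342 .
\]

\emph{One large coordinate, $k=4$.} The three small coordinates lie in a simplex of volume $1/6$. This part is at most $\frac26\cdot\frac16\cdot\frac{30}{4^3\cdot17}<0.002$.

\emph{No large coordinate, $k=3$.} The region is a triangle of area $81/2$, whose vertices are the permutations of $(13,13,4)$. Dividing it into four triangles through the midpoints of its sides gives the bound
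\[
\frac26\cdot\frac{81}2\Big(\frac14\cdot\frac{30}{13^2\cdot4}+\frac34\cdot\frac{30}{13\cdot8.5^2}\Big)<0.474 .
\]

\emph{No large coordinate, $k=4$.} Let $r_1$ be the largest coordinate and $r_4$ the smallest. If $r_1+r_4>17$, then the three coordinates other than $r_1$ have pairwise sums below $13$ and total above $17$. These conditions define a tetrahedron of volume $125/12$, on which the product is at least $4\cdot4\cdot9\cdot13=1872$. If $r_1+r_4<13$, then the three coordinates other than $r_4$ lie in $(8,13-r_4)$. This region has volume $\int_4^{9/2}\frac12(9-2r_4)^2\,dr_4=1/12$. Together they give at most
\[
\frac36\Big(\frac{125}{12}\cdot\frac{30}{1872}+\frac1{12}\cdot\frac{30}{4\cdot8^3}\Big)<0.085 .
\]

\emph{No large coordinate, $k=5$.} The product is at least $4^4\cdot14=3584$. If the two largest coordinates have sum below $13$, then all $r_i<22/3$, which defines a simplex of volume $(20/3)^4/24<83$. Otherwise some three coordinates have sum below $13$, and this happens on a set of volume at most $10\cdot\frac16\cdot9=15$. This part is at most $\frac4{120}\cdot98\cdot\frac{30}{3584}<0.028$.

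\emph{No large coordinate, $k=6,7$.} Using the whole simplex $r_i\ge4$, we get at most
\[
\frac5{6!}\cdot\frac{6^5}{5!}\cdot\frac{30}{4^5\cdot10}+\frac6{7!}\cdot\frac{2^6}{6!}\cdot\frac{30}{4^6\cdot6}<0.002 .
\]

In total $I<0.933$. By \eqref{exceptional}, the prime ideals of degree greater than one make a negligible contribution to \eqref{lower}. For all the others $|F(x,y)|=\N\fp$ is prime. Since $\XX>0.9XY$ and $0.9\cdot0.067>1/20$, Theorem \ref{mainthm} follows. \qed

\end{document}
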